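\documentclass[a4paper, 11pt, leqno]{article}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{enumitem}
\usepackage[textwidth=16cm,centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dv}{div}
\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\ta}{\tilde{a}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm{d}}

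\title{Lifting for non-abelian gauge fields of finite mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\tG\to G$ be a covering of a compact, connected Lie group, or a surjective homomorphism onto a finite group. We show that every $G$-valued gauge field on $\Z^d$ has a $\tG$-valued lifting whose curvature has comparable $L^1$-norm. Neither the groups nor the kernel need be abelian. It follows that the monopoles of a connection with curvature $F$ bound a chain of mass at most $C\int\abs{F}$, for every compact, connected structure group. It also follows that the monodromy of any cubical defect of codimension two factors through a free group, outside a set of comparable measure.
\end{abstract}

\section{Introduction}

Let $G$ be a group with a bi-invariant distance, such as a compact Lie group or a finite group, and write $\abs{g}$ for the distance of $g$ from the identity. A \emph{gauge field} $a$ on $\Z^d$ assigns an element of $G$ to each oriented edge, with opposite edges receiving inverse elements. The holonomy $a(\gamma)$ of a path $\gamma$ is the ordered product along $\gamma$. The \emph{mass} of $a$ is
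\[
 \M(a) := \sum_{\sigma}\abs{a(\partial\sigma)},
\]
where $\sigma$ runs over the unit squares (plaquettes). This is the $L^1$-norm of the curvature. It is also the weighted measure of the \emph{defect set}, the union of the $(d-2)$-faces dual to the plaquettes with non-trivial holonomy. Given a covering homomorphism
\[
 \pi\colon\tG\to G,
\]
a \emph{lifting} of $a$ is a $\tG$-valued gauge field $\ta$ with $\pi\circ\ta=a$.

\medskip
\textbf{Lifting problem.} Is there always a lifting with $\M(\ta)\le C\,\M(a)$, for a constant $C$ independent of $a$?

\medskip
If values are attached to vertices instead of edges, the mass becomes the total variation and we recover the lifting problem in BV. That problem was solved for the circle by Giaquinta, Modica and Sou\v{c}ek~\cite{GMS} and D\'avila and Ignat~\cite{DI}; see~\cite{IL} for projective spaces. Canevari and Orlandi solved it for closed manifolds with abelian fundamental group~\cite{CO1} and then for all closed manifolds~\cite{CO}, proving a conjecture of Bethuel and Chiron~\cite{BC}. These theorems control the jumps of a lifting, which lie on hypersurfaces. The problem above concerns the defects on which such hypersurfaces end.

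When the groups are abelian, the holonomies form a cycle, and the problem belongs to the theory of minimal surfaces. L.~C.~Young~\cite{LCY} found a curve in $\R^4$ whose double bounds less than twice its least area. R.~Young~\cite{Young} limited this phenomenon by proving that cycles modulo $\nu$ lift to integral cycles of comparable mass, with a constant depending on $\nu$. The covering $\R\to\R/\Z$ corresponds to the question, left open in~\cite{Young}, whether integral and real least masses are comparable. A positive answer was given very recently in~\cite{NIF}. Both results hold in every codimension. For the link between BV-lifting and Plateau's problem in codimension one, see~\cite{CL}.

We know of no corresponding result for non-abelian groups. Non-abelian defects occur in ordered media~\cite{Mermin}, in limits of Ginzburg--Landau minimisers~\cite{CFW} and in lattice gauge theory~\cite{MP}. They cannot be added, so they cannot be split into sums of simpler cycles as in~\cite{Young}, and they cannot cross freely~\cite{PT}. New obstructions appear already for $d=3$. Label the components of a Hopf link with the half-turns about two orthogonal axes. These rotations commute, but their lifts to $\mathrm{SU}(2)$ do not, so any lifting has an additional defect joining the two components. Obstructions of this kind may occur at many scales. The difficulty is to pay for all of them with a single multiple of $\M(a)$.

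\paragraph{Setting.}
A \emph{norm} on a group is the distance to the identity for a bi-invariant metric. Thus it is subadditive, and invariant under inversion and conjugation. We consider a surjective homomorphism $\pi\colon\tG\to G$ of normed groups, with kernel $K$, such that $\abs{\pi(z)}\le\abs{z}$ for all $z$. We assume that, for some constants $0<\rho\le D$ and $\Lambda$, the following conditions hold.
\begin{enumerate}[label=(H\arabic*)]
 \item Every $g\in G$ with $\abs{g}<\rho$ has a lift of the same norm, and every non-trivial element of $K$ has norm at least $2\rho$.
 \item Every $g\in G$ has a lift of norm at most $D$.
 \item For every $g\in G$, the norms of the lifts of $g$ take at most $\Lambda$ values in $[0,\,3D]$.
\end{enumerate}
These conditions are satisfied in each of the following cases:
\begin{itemize}
 \item $G$ is a compact, connected Lie group with a bi-invariant Riemannian metric, and $\tG$ is any connected covering group, with the pull-back metric;
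 \item $G$ is finite, $\tG$ has a conjugation-invariant word norm and $G$ has the quotient norm;
 \item $G$ and $\tG$ are arbitrary groups in which all non-trivial elements have norm $1$. In this case the mass counts the defective plaquettes, and $\rho=1/2$, $D=1$, $\Lambda=2$.
\end{itemize}

\begin{theorem}\label{th:main}
Let $d\ge3$ and assume \textup{(H1)--(H3)}. Let $a$ be a $G$-valued gauge field on $\Z^d$ with finitely many non-trivial plaquette holonomies. Then $a$ has a lifting $\ta$ such that
\[
 \M(\ta)\le C\,\M(a),
\]
where $C$ depends only on $d$, $\rho$, $D$ and $\Lambda$.
\end{theorem}

In codimension two, Theorem~\ref{th:main} contains the abelian results above, which we do not use. For instance, let $S$ be a real cubical $(d-2)$-chain with integral boundary. Then $S$ modulo $1$ is the curvature of an $\R/\Z$-valued field. Subtracting from $S$ the curvature of a lifting, we obtain an integral chain with the same boundary and comparable mass.

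Our first application is an estimate for minimal connections, in the sense of Brezis, Coron and Lieb~\cite{BCL}. Let $G$ be a compact, connected Lie group, let $\Gamma\subseteq\R^d$ be a compact polyhedron of dimension at most $d-3$, and let $P$ be a principal $G$-bundle over $\R^d\setminus\Gamma$. On a small $2$-sphere that links a $(d-3)$-face of $\Gamma$, the bundle is classified by an element of $\pi_1(G)$. With these multiplicities $\Gamma$ becomes a cycle $T$, the \emph{monopole cycle} of $P$. We identify $\pi_1(G)$ with the kernel of the universal covering, and give it the induced norm.

\begin{theorem}\label{th:monopoles}
Let $F$ be the curvature of a smooth connection on $P$, and suppose that $F$ vanishes outside a bounded set. Then $T=\partial S$ for a polyhedral chain $S$, with coefficients in $\pi_1(G)$, of mass
\[
 \M(S)\le C_{d,G}\int_{\R^d\setminus\Gamma}\abs{F}.
\]
\end{theorem}

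When $G=\mathrm{U}(1)$, the curvature is itself a real filling of $T$, up to a constant factor. When $G$ is semisimple, the charges are torsion elements and no differential form detects them.

The second application holds for all fundamental groups at once.

\begin{theorem}\label{th:free}
Let $d\ge3$ and let $\Sigma$ be a finite union of $(d-2)$-faces of a cubical grid in $\R^d$. There is a finite union $\Sigma'\supseteq\Sigma$ of such faces, with
\[
 \HH^{d-2}(\Sigma')\le C_d\,\HH^{d-2}(\Sigma),
\]
such that $\pi_1(\R^d\setminus\Sigma')\to\pi_1(\R^d\setminus\Sigma)$ factors through a free group. Moreover, there is a smooth, embedded, co-oriented hypersurface $S$, closed in $\R^d\setminus\Sigma'$, with the following property. Any continuous map from $\R^d\setminus\Sigma$ to a connected manifold $\NN$ has a lifting to the universal covering of $\NN$ that is continuous outside $\Sigma'\cup S$, and jumps across each component of $S$ by a fixed deck transformation.
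\end{theorem}

Thus the jump set of a lifting can be chosen so that its boundary and its junctions, taken together, are controlled by the defects of the map.

The proof of Theorem~\ref{th:main} has two parts. Going from small scales to large ones, we deform the defect set by a flow that decreases a modified mass. The dissipation bounds the number of places and scales at which the defect is neither negligible nor close to a plane. Coming back down, we lift one scale at a time. New defects must be created at the bad places, and they interfere with the old ones at later stages. We confine them to the walls of a shifted grid, so that the interference decays geometrically.

Several ingredients are borrowed. Counting non-flat cubes over all scales is an idea of David and Semmes~\cite{DS}, brought to lifting problems by Young~\cite{Young}. Our flow is related to Brakke's regularised flows~\cite{Brakke} and to the mean shift of~\cite{FH}, and the computation follows Huisken's monotonicity formula~\cite{Huisken}. Averaging over grids goes back to Federer and Fleming~\cite{FF}, the cell-by-cell extension is as in Luckhaus~\cite{Luckhaus}, and averaging over a threshold is as in~\cite{DI}.

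Section~\ref{sect:prelim} collects three lemmas. In Section~\ref{sect:scales} we approximate a gauge field at all scales. Theorem~\ref{th:main} is proved in Section~\ref{sect:main}, and the applications in Section~\ref{sect:appl}.

\section{Preliminaries}\label{sect:prelim}

We write $Q(x,r):=x+[-r,\,r]^d$. By (H2), all elements of $G$ have norm at most $D$. By (H1), an element $g$ with $\abs{g}<\rho$ has exactly one lift of norm less than $\rho$. We call it the \emph{small lift}; its norm is $\abs{g}$.

\subsection{Singular bundles}

A \emph{singular bundle} $\A$ consists of a compact polyhedron $\Sigma\subseteq\R^d$ of dimension at most $d-2$ and a flat principal $G$-bundle over $\R^d\setminus\Sigma$. For $\HH^{d-2}$-a.e.\ $x\in\Sigma$, let $w(x)$ be the norm of the holonomy along a small circle that links $\Sigma$ at $x$. We set
\[
 \mu_\A:=w\,\HH^{d-2}\llcorner\Sigma
\]
and call $\mu_\A(\R^d)$ the mass of $\A$. The boundary of a triangle $\sigma$ in general position is a product of conjugates of linking circles. Hence
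\begin{equation}\label{stokes}
 \text{the holonomy of $\partial\sigma$ has norm at most } \sum_{x\in\sigma\cap\Sigma}w(x).
\end{equation}
The same notions apply in $\R^{d+1}$.

\begin{lemma}\label{lemma:surgery}
There is $\Theta=\Theta(d,D)$ with the following property. If $\sup_x\mu_\A(Q(x,1))>\Theta$, then $\A$ can be modified inside a closed cube of side $4$ so that its mass decreases by at least $1$.
\end{lemma}

\begin{proof}
Let $m$ be the supremum. We may assume that $\mu_\A(Q(0,1))\ge m/2$. For $z\in[0,\,1]^d$, divide $Z:=Q(z,2)\supseteq Q(0,1)$ into cubes of side $1/q$, where $q$ is an integer. For a.e.\ $z$, all faces of this grid are transverse to $\Sigma$. For $2\le l\le d-1$, let $m_l$ be the $w$-weighted $\HH^{l-2}$-measure of the part of $\Sigma$ on the $l$-faces contained in $\partial Z$. These faces lie in at most $Cq^{d-1-l}$ coordinate planes, and $\mu_\A(Q(0,3))\le3^dm$. By the coarea formula we can choose $z$ so that
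\[
 \sum_{l=2}^{d-1}q^{l-d}m_l\le Cm/q,\qquad C=C(d).
\]
Keep the bundle on $\partial Z$ and outside $Z$, and extend it arbitrarily over the remaining vertices and edges. Then extend it over the remaining $l$-faces, for $l=2,\ldots,d$ in turn, as the pull-back by the radial projection from the centre of the face to its boundary. Let $m'_l$ be the weighted $\HH^{l-2}$-measure of the singular set created on these faces. Each $2$-face receives one singular point, so $m'_2\le CDq^d$. For $l\ge3$, the singular set of a face is the cone over that of its boundary, with the same weights. Therefore $m'_l\le Cq^{-1}(m'_{l-1}+m_{l-1})$, and
\[
 m'_d\le CDq^2+Cm/q.
\]
Fix $q=q(d)$ so that the last term is at most $m/4$. The mass has decreased by at least $m/4-CDq^2$, which exceeds $1$ if $m$ is large.
\end{proof}

\subsection{A monotone flow}

Given $c>0$, $r>0$ and a finite measure $\mu$, we define
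\[
 h_r(z):=r^{2-d}e^{-\abs{z}^2/(2r^2)},\qquad
 E_r(\mu):=\mu(\R^d)-c\iint h_r(x-y)\,\d\mu(x)\,\d\mu(y).
\]
If $\mu=\mu_\A$ and $\varphi$ is a $C^1$ diffeomorphism or a piecewise-affine homeomorphism, we set $\mu^\varphi:=\varphi_\#(J_\varphi\,\mu)$, where $J_\varphi$ is the Jacobian of $\varphi$ along $\Sigma$. This is the measure associated with the transported bundle.

\begin{lemma}\label{lemma:flow}
Let $b>1$, $\Theta>0$ and $0<\delta\le1/2$. If $c$ is small enough in terms of $d$, $b$, $\Theta$ and $\delta$, the following holds. Let $\mu=\mu_\A$ satisfy $\sup_x\mu(Q(x,1))\le\Theta$. Then there are $C^1$ diffeomorphisms $\varphi_s$, $1\le s\le b$, with $\|\varphi_s-\id\|_{C^1}\le\delta$, such that the measures $\mu_s:=\mu^{\varphi_s}$ satisfy
\[
 E_b(\mu_b)\le E_1(\mu)-c\int_1^b\!\iint\abs{P^\perp(x-y)}^2h_s(x-y)\,\d\mu_s(x)\,\d\mu_s(y)\,\frac{\d s}{s^3}.
\]
Here $P=P_s(x)$ is the orthogonal projection onto the tangent plane to $\varphi_s(\Sigma)$ at $x$, and $P^\perp:=\id-P$.
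\end{lemma}

\begin{proof}
For $\|\varphi-\id\|_{C^1}\le\delta$ and $1\le s\le b$, set
\[
 \theta:=h_s*\mu^\varphi=\int h_s(\,\cdot-\varphi(y))\,J_\varphi(y)\,\d\mu(y),\qquad
 g:=1-2c\theta,\qquad Y:=\frac{cs^2\nabla\theta}{g}.
\]
The function $\theta$ and its derivatives up to order three are bounded, and are Lipschitz functions of $\varphi\in C^1$, with constants that depend only on $d$, $b$ and $\Theta$. For small $c$ we have $g\ge1/2$, and $\varphi\mapsto Y\circ\varphi$ is a Lipschitz map into $C^1$ of size $O(c)$. By Picard's theorem, the problem
\[
 s\,\partial_s\varphi_s=Y\circ\varphi_s,\qquad\varphi_1=\id
\]
has a solution on $[1,\,b]$ that stays within distance $\delta$ of the identity.

Write $\dv_PY:=\mathrm{tr}(P\nabla Y)$. The first variation formula and the symmetry of $h_s$ give
\[
 s\frac{\d}{\d s}E_s(\mu_s)=\int\left(g\dv_PY+\nabla g\cdot Y\right)\d\mu_s-c\iint s\,\partial_sh_s(x-y)\,\d\mu_s\,\d\mu_s.
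\]
The first integrand equals $\dv_P(gY)+P^\perp\nabla g\cdot Y$, and
\[
 P^\perp\nabla g\cdot Y=-2c^2s^2g^{-1}\abs{P^\perp\nabla\theta}^2\le0.
\]
Moreover, with $z:=x-y$,
\[
 \dv_P(gY)(x)=c\int\Big(2-d+\frac{\abs{Pz}^2}{s^2}\Big)h_s(z)\,\d\mu_s(y),\qquad
 s\,\partial_sh_s(z)=\Big(2-d+\frac{\abs{z}^2}{s^2}\Big)h_s(z).
\]
Subtracting and integrating in $s$ proves the lemma.
\end{proof}

\subsection{Loops around a plane}

Consider finitely many points of $\R^2$, such that no segment between two of them contains the origin. A \emph{loop} is a closed polygonal path through some of these points. A triangle is \emph{free} if it does not contain the origin. Each edge subtends an angle less than $\pi$ at the origin, so loops with at most four edges have winding number $0$ or $\pm1$. The boundary of a triangle has winding number $0$ exactly when the triangle is free.

\begin{lemma}\label{lemma:loop}
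A loop with at most $\ell$ edges and winding number zero can be contracted by cancelling backtracks and moving across at most $\ell^2$ free triangles, whose vertices lie on the loop.
\end{lemma}

\begin{proof}
After a small perturbation, the vertices of the loop have distinct arguments. If they lie in an open half-plane bounded by a line through the origin, all triangles are free, and we cone the loop to a vertex. Otherwise, order the vertices cyclically by their argument. Consecutive vertices differ by an angle less than $\pi$. Using at most $\ell$ free triangles, we can replace any edge with the path through the consecutive vertices in the angle that it subtends. We obtain a closed path of degree zero in a cycle graph, and this reduces to a point by cancelling backtracks.
\end{proof}

Suppose that the edges are labelled in a normed group. Moving across a triangle multiplies the holonomy by a conjugate of the holonomy of that triangle. So if free triangles have holonomy of norm at most $\eps$, then the loop in Lemma~\ref{lemma:loop} has holonomy of norm at most $\ell^2\eps$. We will apply this in $\R^d$, after projecting along an affine $(d-2)$-plane.

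\section{Approximation at all scales}\label{sect:scales}

Fix an integer $b\ge20$. For $j\ge0$, let $V_j$ be a copy of $\Z^d$ with the supremum distance; it represents the lattice $b^j\Z^d$. For $u\in V_j$, let $N_k(u)\subseteq V_j$ be the closed ball of centre $u$ and radius $k$. The \emph{cluster} of a vertex $u\in V_{j+1}$ is
\[
 \CC(u):=N_4(u)\cup\{v\in V_j\colon\abs{v/b-u}_\infty\le4\}.
\]
An edge or a triangle is a pair or a triple of vertices in a common cluster. Repeated vertices are allowed. We call it \emph{short} if its vertices belong to the same $V_j$ and have mutual distances at most $8$.

A \emph{configuration} of height $J$ consists of points $x(v)\in Q(b^jv,\,b^j/4)$, for $v\in V_j$ and $0\le j\le J$, and of labels $a(v,w)\in G$ on the edges, with $a(w,v)=a(v,w)^{-1}$ and $a(v,v)=1$. An edge or a triangle is said to meet a set if the convex hull of the corresponding points does.

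Let $\alpha\in[\rho/20,\,\rho/10]$ and $\beta\in[2D,\,3D]$. A triangle $\sigma$ is \emph{quiet} if $\abs{a(\partial\sigma)}<\alpha$, and \emph{loud} otherwise. A vertex $u\in V_{j+1}$ is \emph{good} if either $\CC(u)$ contains no loud triangle, or there are an affine $(d-2)$-plane $\Pi_u$ and a number $\eps_u\ge0$, with $10^3\eps_u<\alpha$, such that within $\CC(u)$:
\begin{enumerate}[label=(G\arabic*)]
 \item no edge meets $\Pi_u$;
 \item if $\sigma$ does not meet $\Pi_u$, then $\abs{a(\partial\sigma)}\le\eps_u$;
 \item if $\sigma$ meets $\Pi_u$, then $\sigma$ is loud, and no lift of $a(\partial\sigma)$ has its norm in $[\beta-10^3\eps_u,\,\beta]$.
\end{enumerate}
The other vertices are \emph{bad}. Let $B_j$ be the number of bad vertices in $V_j$.

\begin{prop}\label{prop:scales}
Let $a$ be as in Theorem~\ref{th:main}, with $\M(a)>0$. There are $J\ge1$, a configuration of height $J$ and thresholds $\alpha$, $\beta$ with the following properties.
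\begin{enumerate}[label=(\roman*)]
 \item On the unit edges of $V_0$, the labels are the given field. If a diagonal divides a plaquette $\hat\sigma$ of $V_0$ into triangles $\sigma$, then $\abs{a(\partial\sigma)}\le\abs{a(\partial\hat\sigma)}$.
 \item The sum of $\abs{a(\partial\sigma)}$ over the short triangles of $V_J$ is at most $\alpha/(100d)$.
 \item $\displaystyle\sum_{j=1}^Jb^{j(d-2)}B_j\le C\,\M(a)$, where $C$ depends only on $d$, $b$, $\rho$, $D$ and $\Lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
Constants in this proof may depend on $d$, $b$, $\rho$, $D$ and $\Lambda$. We use a small parameter $\eta\in(0,\,1)$, which is fixed in Step~2. We take $\delta\le\eta/2$ so small that the maps below are bi-Lipschitz, with all tangential Jacobians between $1/2$ and $2$. The constant $c$ is chosen last.

\setcounter{step}{0}
\begin{step}[Flow and surgery]
Let $\Sigma_0$ be the defect set of $a$. Its complement deformation retracts onto the union of the cells of $\Z^d$ that do not meet $\Sigma_0$. Hence $a$ defines a singular bundle $\A_0$ of mass $\M(a)$. We construct singular bundles $\A_j$, with measures $\mu_j$, by induction. When describing the passage from $j$ to $j+1$, we take $b^j$ as the unit of length. In this unit we will have
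\begin{equation}\label{density}
 \sup_x\mu_j(Q(x,1))\le\Theta_1.
\end{equation}
Here $\Theta_1\ge2(b+2)^d\Theta$ is a constant, large enough for \eqref{density} to hold when $j=0$, and $\Theta$ is given by Lemma~\ref{lemma:surgery}. For small $c$, \eqref{density} implies $E_1(\mu_j)\ge\mu_j(\R^d)/2$.

Apply Lemma~\ref{lemma:surgery} as long as possible, say $n_j$ times. We obtain a bundle $\A'_j$ whose measure satisfies $\mu'_j(Q(x,1))\le\Theta$ for all $x$. It agrees with $\A_j$ outside the union $Z_j$ of $n_j$ cubes of side $4$. By \eqref{density}, we have $\mu_j(Z_j)\le C\Theta_1n_j$ and $h_1*\mu_j\le C\Theta_1$. So the double integral in $E_1$ has decreased by at most $C\Theta_1^2n_j$, while the mass has decreased by at least $n_j$. For small $c$,
\begin{equation}\label{drop1}
 E_1(\mu'_j)\le E_1(\mu_j)-n_j/2.
\end{equation}

For $u\in V_{j+1}$, set $Q_u:=Q(bu,5b)$ and
\[
 m(u):=\mu'_j(Q_u),\qquad \xi(u):=\min_\Pi\,\mu'_j\left(\{y\in Q_u\colon\dist(y,\Pi)>\eta\}\right).
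\]
The minimum is over affine $(d-2)$-planes. It is attained, by lower semicontinuity, at a plane $\Pi_u$. Apply Lemma~\ref{lemma:flow} to $\mu'_j$. Since $\abs{\varphi_s-\id}\le\eta/2$, every plane $\Pi$ satisfies
\[
 \int_{Q_u}\dist^2(\varphi_s(y),\Pi)\,\d\mu'_j(y)\ge\frac{\eta^2}{4}\,\xi(u).
\]
Take for $\Pi$ the affine tangent plane at $\varphi_s(x)$, and integrate over $x\in Q_u$. The cubes $Q_u$ have bounded overlap, and $h_s$ is bounded from below at distances comparable to $b$. Therefore, for a constant $c'>0$,
\begin{equation}\label{drop2}
 E_b\big((\mu'_j)^{\varphi_b}\big)\le E_1(\mu'_j)-c'\sum_{u\in V_{j+1}}m(u)\,\xi(u).
\end{equation}

We now return to polyhedra. Let $\chi(t)$ be $0$ for $t\le j+1/4$, $1$ for $t\ge j+3/4$, and affine in between. Let $\Phi_j$ be the piecewise-affine interpolant of
\[
 (x,t)\mapsto\big(x+\chi(t)(\varphi_b(x)-x),\ t\big)
\]
on the standard (Kuhn) triangulation of a grid of mesh $1/(4N)$ in $\R^{d+1}$. Its partial derivatives are difference quotients of the original map. So $\Phi_j$ is a bi-Lipschitz homeomorphism, and it moves points by at most $\delta$. It is the identity for $t\le j+1/4$, and has the form $(\psi(x),t)$ for $t\ge j+3/4$. Let $\A_{j+1}$ be the image of $\A'_j$ under $\psi$. Then \eqref{density} holds at the next scale.

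As $N\to\infty$, $\psi$ and its gradient converge locally uniformly to $\varphi_b$ and its gradient. Hence \eqref{drop2} holds for $\mu_{j+1}$ with an arbitrarily small error. We make this error at most $2^{-j-1}\M(a)$ in the original unit of length. In that unit, $E_1$ and $E_b$ become $b^{-j(d-2)}E_{b^j}$ and $b^{-j(d-2)}E_{b^{j+1}}$. Summing \eqref{drop1} and \eqref{drop2} over $j$, we find that every $\A_j$ has mass at most $4\M(a)$, and that
\begin{equation}\label{carleson}
 \sum_{j\ge0}b^{j(d-2)}\Big(n_j+\sum_{u\in V_{j+1}}m(u)\,\xi(u)\Big)\le C_\eta\,\M(a).
\end{equation}
Finally, let $\B_j$ be the image under $\Phi_j$ of the product bundle $\A'_j\times[j-1/4,\,j+5/4]$.
\end{step}

\begin{step}[Choice of the configuration]
Fix $J$, to be specified below. For $v\in V_j$, $j\le J$, choose a point $(x(v),t(v))$ in $Q(b^jv,\,b^j/4)\times[j-1/4,\,j+1/4]$, and a point in the fibre of $\A_j$ over $x(v)$. An edge with both ends in $V_j$ is labelled by the parallel transport of $\A_j$ along the segment between them. An edge between $V_j$ and $V_{j+1}$ is labelled by the parallel transport of $\B_j$ along the segment in $\R^{d+1}$. If $x(v)\in Z_j$, we identify the fibres of $\A_j$ and $\A'_j$ over $x(v)$ arbitrarily.

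Call $u\in V_{j+1}$ \emph{intact} if $Q_u\cap Z_j=\emptyset$. At most $Cn_j$ vertices are not intact. If $u$ is intact, all the labels in $\CC(u)$ are parallel transports of $\B_j$. For intact $u$, define
\[
 \begin{array}{lll}
 S_u:=\emptyset, & \zeta(u):=m(u) & \text{if } m(u)\le\eta,\\[2pt]
 S_u:=\{x\colon\dist(x,\Pi_u)\le2\eta\}\times\R,\quad & \zeta(u):=\xi(u)\quad & \text{if } m(u)>\eta.
 \end{array}
\]
Let $f_u$ be the sum, over the triangles of $\CC(u)$, of the weights of their intersection points with the singular set of $\B_j$ outside $S_u$. Let $g_u$ be $1$ if some edge of $\CC(u)$ meets $S_u$, and $0$ otherwise.

Suppose first that the points are independent and uniformly distributed. Almost surely, all edges and triangles are in general position with respect to the bundles involved. For a triangle $\sigma$ and a weighted polyhedron $W$ of codimension two in $\R^{d+1}$, the area formula gives
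\[
 \int_{\R^{d+1}}\ \sum_{y\in(\sigma+z)\cap W}w(y)\ \d z\le\HH^2(\sigma)\int_Ww\,\d\HH^{d-1},
\]
and the same holds for Borel subsets of $W$. The vertices of a triangle have a bounded joint density with bounded support, so we may integrate first over their common translation. Since $\Phi_j$ is bi-Lipschitz and moves points by less than $\eta$, we get $\mathbb{E}f_u\le C\zeta(u)$. Similarly $\mathbb{E}g_u\le C\eta$, because the $2\eta$-neighbourhood of a bounded segment in $\R^2$ has area $O(\eta)$.

We need these bounds for all $u$ simultaneously. Add to the functions $f_u$, $g_u$, for each cluster, the indicator of the event that general position fails. For some $\kappa=\kappa(d,b)$, each of these functions depends on at most $\kappa$ points, and each point affects at most $\kappa$ functions. Fix the points one at a time. By Markov's inequality, each point can be chosen so that none of the affected conditional expectations is multiplied by more than $2\kappa$. In the end, every function is at most $(2\kappa)^\kappa$ times its expectation. Thus we have general position, and
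\[
 f_u\le C_0\,\zeta(u),\qquad g_u\le C_0\,\eta\qquad\text{for all intact } u,
\]
with $C_0$ independent of $\eta$ and $J$. We now fix $\eta$ so that $C_0\eta<\min\{1,\,\rho/20\}$. Then $g_u=0$.

Property (i) holds for a suitable choice of points in the fibres. Indeed, the points within supremum distance $1/4$ of a unit edge form a convex set that does not meet $\Sigma_0$. The points within distance $1/4$ of a plaquette meet $\Sigma_0$ only in the dual face, so \eqref{stokes} applies.

If $J$ is large, the mass of $\A_{J-1}$ is arbitrarily small in the unit $b^{J-1}$. Then $n_{J-1}=0$, and $m(u)\le\eta$ for all $u\in V_J$. Every short triangle of $V_J$ lies in some $N_4(u)$. By \eqref{stokes}, the sum in (ii) is at most $C_0\sum_um(u)\le Cb^{-(J-1)(d-2)}\M(a)$. This gives (ii) for large $J$ and any admissible $\alpha$.
\end{step}

\begin{step}[Choice of the thresholds]
Let $u$ be intact. If $m(u)\le\eta$, then all the triangles of $\CC(u)$ are quiet by \eqref{stokes}, so $u$ is good. Suppose that $m(u)>\eta$, and set $\eps_u:=C_0\xi(u)$. Since $g_u=0$, (G1) holds, and a triangle that does not meet $\Pi_u$ does not meet $S_u$. Then \eqref{stokes} gives (G2).

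Two triangles that meet $\Pi_u$ can be oriented and joined by an edge so as to form a loop with eight edges and winding number zero. By Lemma~\ref{lemma:loop}, the norms of their holonomies differ by at most $64\eps_u$. Consequently, $u$ is good unless one of the following happens:
\begin{itemize}
 \item $10^3\eps_u\ge\alpha$;
 \item $\alpha$ lies between the least and the greatest of these norms;
 \item $\beta$ is within $10^3\eps_u$ of the norm, at most $3D$, of a lift of the holonomy of a triangle in $\CC(u)$.
\end{itemize}
Choose $\alpha$ and $\beta$ uniformly in their intervals. By (H3), these events have probability at most $C\eps_u\le C\eta^{-1}m(u)\xi(u)$. By \eqref{carleson}, the expected value of the sum in (iii) is at most $C\,\M(a)$. So (iii) holds for some $\alpha$ and $\beta$. \qedhere
\end{step}
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sect:main}

If $\M(a)=0$, then $a(v,w)=g(v)^{-1}g(w)$ for some function $g$, and it suffices to lift $g$. Otherwise, we apply Proposition~\ref{prop:scales}, with an integer $b=b(d)$ that is fixed in Step~4. We construct lifts $\ta$ of the labels of the short edges of $V_j$, for $j=J,\,J-1,\,\ldots,\,0$.

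Once this has been done for $V_j$, we associate a number $X(\sigma)\ge0$ with each short triangle $\sigma$ of $V_j$.
\begin{itemize}
 \item If $\sigma$ is quiet, then $\ta(\partial\sigma)$ is the product of an element $k_\sigma\in K$ and the small lift of $a(\partial\sigma)$. We set $X(\sigma):=\abs{k_\sigma}$.
 \item If $\sigma$ is loud, we set $X(\sigma):=\abs{\ta(\partial\sigma)}$ when this norm is at least $\beta$, and $X(\sigma):=0$ otherwise.
\end{itemize}
We call $\sigma$ \emph{exceptional} if $X(\sigma)>0$. A triangle with a repeated vertex is not exceptional. In all cases,
\begin{equation}\label{X}
 X(\sigma)-\alpha\le\abs{\ta(\partial\sigma)}\le X(\sigma)+\beta,\qquad
 \abs{\ta(\partial\sigma)}\le X(\sigma)+\frac{\beta}{\alpha}\abs{a(\partial\sigma)}.
\end{equation}
A vertex $u\in V_j$ is \emph{mixed} if $N_4(u)$ contains both a loud triangle and an exceptional one. Let $I_j$ be the number of mixed vertices of $V_j$. A good vertex that is not mixed is called \emph{clean}.

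\setcounter{step}{0}
\begin{step}[The top level]
Let $s\le\alpha/(100d)$ be the sum in Proposition~\ref{prop:scales}\,(ii). Join the origin of $V_J$ to each vertex by changing the coordinates in order. After a change of gauge $a(v,w)\mapsto g(v)a(v,w)g(w)^{-1}$, the labels along these paths are trivial. Any unit edge, together with two such paths, bounds a strip of distinct plaquettes, so its label has norm at most $s$. Comparing a short edge with a monotone lattice path, we see that its label has norm at most $9ds$. Take the small lifts of these labels, and undo the change of gauge by means of any lift of $g$. Then $\abs{\ta(\partial\sigma)}<\alpha$ for every short triangle. Hence $X=0$ on $V_J$ and $I_J=0$.
\end{step}

\begin{step}[From $V_{j+1}$ to $V_j$]
We begin with a geometric observation. The convex hull of the points $x(u')$, $u'\in N_3(u)$, contains the cube $Q(b^{j+1}u,\,\frac52b^{j+1})$. If a plane $\Pi_u$ meets this cube, then by Carath\'eodory's theorem it meets a triangle of $N_3(u)$. It follows that
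\begin{equation}\label{surround}
 \parbox{.85\textwidth}{if $u$ is good and $N_3(u)$ contains no loud triangle, then every triangle of $\CC(u)$ whose points lie in $Q(b^{j+1}u,\,\frac52b^{j+1})$ is quiet.}
\end{equation}

Let $\omega\in\{0,\ldots,b-1\}^d$, to be chosen in Step~4. Define $p\colon V_j\to V_{j+1}$ by $p(v):=\lfloor(v+\omega)/b\rfloor$, coordinate by coordinate. Then $\abs{v/b-p(v)}_\infty<1$, and $p$ maps short edges to edges of length at most $1$. Choose arbitrary lifts of the labels $a(p(v),v)$. Fix an orientation for each short edge $e=(v,w)$ of $V_j$, and let $q_e$ be the loop
\[
 q_e:=(p(v),\,v,\,w,\,p(w),\,p(v)).
\]
As $\ta(e)$ ranges over the lifts of $a(e)$, $\ta(q_e)$ ranges over all the lifts of $a(q_e)$.

For each good $u\in V_{j+1}$, we define a loop $\lambda_u$ based at $u$, an element $z_u\in\tG$, and an integer $k(e)$ for each edge $e=(v,w)$ with $p(v)=u$.
\begin{itemize}
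 \item If $N_3(u)$ contains no loud triangle, then $\lambda_u$ is constant, $z_u:=1$ and $k(e):=0$.
 \item Otherwise, $\lambda_u$ goes from $u$ to a loud triangle of $N_3(u)$, runs round it and comes back. It has at most five edges, and we may assume that its winding number about $\Pi_u$ is $1$. We let $k(e)\in\{0,\pm1\}$ be the winding number of $q_e$. If $u$ is clean, we set $z_u:=\ta(\lambda_u)$. If $u$ is mixed, we let $z_u$ be any lift of $a(\lambda_u)$ with $\abs{z_u}\le D$.
\end{itemize}
In all cases $\abs{z_u}\le\beta$. The loop $\ell_e:=q_e\lambda_u^{-k(e)}$ has at most nine edges. It can be contracted across at most $81$ quiet triangles with vertices on $\ell_e$, and $\abs{a(\ell_e)}<2\alpha$. This follows from \eqref{surround} in the first case, and from Lemma~\ref{lemma:loop} and (G2) in the second.

We can now define $\ta(e)$. If $p(v)$ and $p(w)$ are both clean, or if $p(v)=p(w)$ is good, we require that
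\begin{equation}\label{rule}
 \ta(q_e)\,z_{p(v)}^{-k(e)}\ \text{ be the small lift of } a(\ell_e).
\end{equation}
For any other edge, we choose $\ta(e)$ so that $\abs{\ta(q_e)}\le D$. Thus $\abs{\ta(q_e)}\le4D$ for all $e$.
\end{step}

\begin{step}[The triangles of $V_j$]
Let $\sigma=(v_0,v_1,v_2)$ be a short triangle of $V_j$, let $u_i:=p(v_i)$, and let $p\sigma:=(u_0,u_1,u_2)$. By conjugation invariance, $\ta(\partial\sigma)$ is within distance $\sum_{e\subset\sigma}\abs{\ta(q_e)}$ of a conjugate of $\ta(\partial p\sigma)$. By \eqref{X},
\begin{equation}\label{crude}
 X(\sigma)\le X(p\sigma)+16D.
\end{equation}
We call $\sigma$ \emph{ordinary} if the $u_i$ are all clean, or all equal to the same good vertex. Then the three edges of $\sigma$ satisfy \eqref{rule}. We claim that for an ordinary triangle,
\begin{equation}\label{ordinary}
 \parbox{.85\textwidth}{either $X(\sigma)=0$, or else $X(\sigma)=X(p\sigma)$ and every triangle of $V_j$ contained in $N_8(v_0)$ is quiet.}
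\end{equation}

Suppose first that none of the sets $N_3(u_i)$ contains a loud triangle. Since $b\ge20$, \eqref{surround} shows that $p\sigma$ and all the triangles in $N_8(v_0)$ are quiet. Moreover, $\abs{\ta(q_e)}<2\alpha$ for the three edges. Hence $k_\sigma$ is within distance $8\alpha<2\rho$ of a conjugate of $k_{p\sigma}$. Both elements belong to $K$, so they coincide by (H1). This gives the second alternative.

Suppose now that $N_3(u_0)$, say, contains a loud triangle. Write $\Pi:=\Pi_{u_0}$ and $\eps:=\eps_{u_0}$. The three loops $\ell_e$ lie in $\CC(u_0)$, and each of them can be contracted across at most $81$ quiet triangles of this cluster. These triangles do not meet $\Pi$, by (G3). So each $\ell_e$ has winding number zero about $\Pi$, and the element in \eqref{rule} has norm at most $81\eps$. Let $k$ be the winding number of $\partial\sigma$ about $\Pi$. It is $0$ if $\sigma$ is quiet and $\pm1$ if $\sigma$ is loud. There are two cases.

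If the $u_i$ are all equal and mixed, then $\ta(\partial\sigma)$ is within distance $243\eps<\alpha$ of a conjugate of $z_{u_0}^k$. Its norm is less than $\alpha$ if $\sigma$ is quiet, and less than $D+\alpha<\beta$ if $\sigma$ is loud. So $X(\sigma)=0$.

If the $u_i$ are clean, then $z_{u_i}=\ta(\lambda_{u_i})$. For an edge $e=(v,w)$ of $\sigma$, the path $(p(v),v,w,p(w))$ equals, up to backtracks, $\ell_e$ followed by the path
\[
 \gamma_e:=\lambda_{p(v)}^{k(e)}\cdot(p(v),p(w)).
\]
Traversing the three paths $\gamma_e$ in the direction of $\partial\sigma$, we obtain a loop $\gamma$ in $N_4(u_0)$, based at $u_0$, with at most $18$ edges and winding number $k$. The element $\ta(\partial\sigma)$ is within distance $243\eps$ of a conjugate of $\ta(\gamma)$. As $u_0$ is not mixed, $N_4(u_0)$ contains no exceptional triangle. Hence its triangles that do not meet $\Pi$ have lifted holonomy of norm at most $\eps$. Also $\abs{z_{u_0}}<\beta$, and therefore $\abs{z_{u_0}}<\beta-10^3\eps$ by (G3). Lemma~\ref{lemma:loop}, applied to $\gamma\lambda_{u_0}^{-k}$, gives $|\ta(\gamma)z_{u_0}^{-k}|\le23^2\eps$. Altogether,
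\[
 \abs{\ta(\partial\sigma)}\le\abs{k}\abs{z_{u_0}}+772\,\eps.
\]
This is less than $\alpha$ if $\sigma$ is quiet, and less than $\beta$ if $\sigma$ is loud. Again $X(\sigma)=0$, and \eqref{ordinary} is proved.
\end{step}

\begin{step}[Counting the mixed vertices]
In this step, $C_1$ and $C_2$ depend on $d$ only. Let $v\in V_j$ be mixed. Then $N_4(v)$ contains a loud triangle $\sigma'$ and an exceptional triangle $\sigma$. By \eqref{ordinary}, $\sigma$ is not ordinary. One possibility is that $p\sigma$ has a bad vertex. This accounts for at most $C_2b^dB_{j+1}$ vertices $v$.

Otherwise, $p$ is not constant on $N_4(v)$, and $p\sigma$ has a vertex $u$ that is good and mixed. Then $\abs{v/b-u}_\infty\le2$, so $\sigma'$ belongs to $\CC(u)$ and meets $\Pi_u$. Hence $v$ lies in the set
\[
 U:=\bigcup_{u\text{ good and mixed}}\left\{v\in V_j\colon\abs{v/b-u}_\infty\le2,\ \ Q(b^jv,\,5b^j)\cap\Pi_u\ne\emptyset\right\}.
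\]
This set does not depend on $\omega$, and it has at most $C_1b^{d-2}I_{j+1}$ elements. For a fixed $v$, the proportion of shifts $\omega$ for which $p$ is not constant on $N_4(v)$ is at most $8d/b$. We choose $\omega$ so that this happens for at most the same proportion of the elements of $U$.

Now fix an integer $b\ge\max\{20,\,16dC_1\}$. We obtain
\[
 I_j\le\tfrac12\,b^{d-2}I_{j+1}+C_2b^dB_{j+1}.
\]
Multiply by $b^{j(d-2)}$ and sum over $j$. Since $I_J=0$, Proposition~\ref{prop:scales}\,(iii) gives
\begin{equation}\label{mixed}
 \sum_{j=1}^Jb^{j(d-2)}(I_j+B_j)\le C\,\M(a).
\end{equation}
\end{step}

\begin{step}[Conclusion]
Let $p_j\colon V_0\to V_j$ be the composition of the maps $p$. It has the form $p_j(v)=\lfloor(v+\omega')/b^j\rfloor$. Call a short triangle of $V_j$, $j<J$, \emph{new} if its vertices are distinct and it is not ordinary. The image under $p$ of a new triangle has a bad or mixed vertex, so $V_j$ contains at most $C(I_{j+1}+B_{j+1})$ new triangles. By \eqref{crude}, \eqref{ordinary} and Step~1, every short triangle $\sigma$ of $V_0$ satisfies
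\[
 X(\sigma)\le16D\cdot\#\{j<J\colon p_j\sigma\text{ is new}\}.
\]
A triangle of $V_j$ with distinct vertices is the image of at most $Cb^{j(d-2)}$ short triangles $\sigma$ of $V_0$. This is clear for $j=0$. For $j\ge1$, each coordinate of $p_j$ takes at most two values on $\sigma$, so at least two coordinates must be non-constant. Thus $\sigma$ lies within distance $8$ of a $(d-2)$-face of a given cube of side $b^j$, and the bound follows. Together with \eqref{mixed}, this yields
\[
 \sum_\sigma X(\sigma)\le C\sum_{j<J}b^{j(d-2)}(I_{j+1}+B_{j+1})\le C\,\M(a).
\]
Divide each plaquette of $V_0$ into two triangles. By the last inequality in \eqref{X} and Proposition~\ref{prop:scales}\,(i), the restriction of $\ta$ to the unit edges is a lifting of $a$ with
\[
 \M(\ta)\le\sum_\sigma X(\sigma)+\frac{2\beta}{\alpha}\,\M(a)\le C\,\M(a).
\]
The theorem is proved. \qed
\end{step}

By (H1), the lifting also has finitely many non-trivial plaquette holonomies.

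\section{Proof of Theorems~\ref{th:monopoles} and~\ref{th:free}}\label{sect:appl}

\begin{proof}[Proof of Theorem~\ref{th:monopoles}]
Let $\tG\to G$ be the universal covering. Its kernel $K=\pi_1(G)$ is central. Consider the grid $z+h\Z^d$, with $z\in[0,\,h]^d$. For a.e.\ $z$, its $2$-skeleton avoids $\Gamma$ and its $3$-faces are transverse to $\Gamma$. Trivialise $P$ at the vertices, so that parallel transport defines a gauge field $a$.

Over a plaquette $\sigma$ the bundle is trivial, and the connection lifts to $\tG$. This gives a canonical lift $H(\sigma)$ of $a(\partial\sigma)$. When a loop is deformed, the derivative of its holonomy is an integral of conjugates of $F$. Hence
\[
 \abs{a(\partial\sigma)}\le\abs{H(\sigma)}\le C\int_\sigma\abs{F}\,\d\HH^2.
\]
Let $\ta$ be given by Theorem~\ref{th:main}, and set $k(\sigma):=\ta(\partial\sigma)H(\sigma)^{-1}\in K$. Let $S_z:=\sum_\sigma k(\sigma)\,\sigma^*$, where $\sigma^*$ is the oriented dual face. Then
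\[
 \M(S_z)\le Ch^{d-2}\sum_\sigma\int_\sigma\abs{F}\,\d\HH^2,
\]
and the mean of the right-hand side over $z$ is at most $C\int\abs{F}$.

Extend the trivialisation over each edge $e$ in such a way that the path in $G$ described by parallel transport lifts to a path from $1$ to $\ta(e)$. Then $k(\sigma)\in\pi_1(G)$ is, up to a fixed sign, the obstruction to extending the trivialisation over $\sigma$. So the sum of $k$ over the boundary of a $3$-face $\tau$ classifies $P$ on $\partial\tau$. It is therefore the intersection number $T\cdot\tau$. With a suitable choice of sign,
\[
 \partial S_z=T_z:=\sum_\tau(T\cdot\tau)\,\tau^*.
\]
The chain $T_z$ is the Federer--Fleming projection of $T$ onto the dual grid. By the deformation theorem (\cite{FF}; see~\cite{White} for general coefficients), $T-T_z=\partial R_z$ for a polyhedral chain $R_z$ whose mean mass is at most $Ch\,\M(T)$. Hence, for a suitable $z$, the chain $S_z+R_z$ has boundary $T$ and mass at most $C\int\abs{F}+Ch\,\M(T)$. If $\int\abs{F}>0$, we conclude by taking $h$ small. If $F=0$, then $T$ has flat norm zero, so $T=0$.
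\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:free}]
By scaling and translation, we may assume that the grid is dual to $\Z^d$. Then $\R^d\setminus\Sigma$ deformation retracts onto a subcomplex of $\Z^d$. This subcomplex contains all the edges, and exactly those plaquettes whose dual faces are not in $\Sigma$. Let $G:=\pi_1(\R^d\setminus\Sigma,\,0)$. Fix a lattice path from $0$ to each vertex, and let $a(e)\in G$ be the class of the loop formed by $e$ and the paths to its endpoints. The holonomy of a loop based at $0$ is then its homotopy class.

Choose a surjection $\tG\to G$ from a free group, and give norm $1$ to all non-trivial elements of both groups. Then $\M(a)\le\HH^{d-2}(\Sigma)$. Let $\ta$ be given by Theorem~\ref{th:main}, and let $\Sigma'$ be the union of $\Sigma$ and the defect set of $\ta$. We have $\HH^{d-2}(\Sigma')\le C_d\,\HH^{d-2}(\Sigma)$. The holonomy of $\ta$ is a homomorphism $\pi_1(\R^d\setminus\Sigma')\to\tG$, and its composition with $\pi$ is induced by the inclusion. This proves the first assertion.

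The image of this homomorphism is free and finitely generated. So the homomorphism is induced by a map $f$ from $\R^d\setminus\Sigma'$ to a finite bouquet of circles. We may take $f$ smooth near, and transverse to, the midpoints of the circles. Let $S$ be the inverse image of the midpoints. A loop that avoids $\Sigma'\cup S$ is mapped by $f$ into a contractible set, so it is null-homotopic in $\R^d\setminus\Sigma$. Therefore, any continuous map $u\colon\R^d\setminus\Sigma\to\NN$ lifts continuously on each component of $\R^d\setminus(\Sigma'\cup S)$. Near a point of $S$, the lifting extends continuously from either side. The two extensions are liftings of the same continuous map, so they differ by a deck transformation, which is locally constant along $S$.
\end{proof}

\end{document}
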